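\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\bE}{\mathbf E}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\dist}{\mathrm{dist}}

\title{Strict convexity of the surface tension and Gibbs measures for the Ising model in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the surface tension of the Ising model on $\bbZ^d$, $d\ge3$, is strictly convex at every temperature below the critical one. Equivalently, the Wulff crystal has neither edges nor corners. We deduce that no Gibbs measure exhibits an interface shaped like a wedge, a corner, or the boundary of any polyhedral cone other than a half-space.

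The argument is non-perturbative. If the surface tension had a flat piece, a zigzag interface would be as cheap as a planar one. We hold two zigzags in place by a weak magnetic field. A duplication argument then shows that uncrossing them lowers the free energy by more than the field can account for.
\end{abstract}

\tableofcontents

\section{Introduction}

The Ising model is the basic example of a lattice system with phase coexistence. For $\beta>\beta_c$ it has two pure phases, with magnetisations $\pm m^*$, and every translation invariant Gibbs measure is a mixture of them~\cite{Bod06}. Describing the remaining Gibbs measures amounts to deciding which interfaces between the two phases survive in infinite volume.

In the plane, none does. This is the theorem of Aizenman~\cite{Aiz80} and Higuchi~\cite{Hig81}; see also~\cite{GH00}. It was extended to the low-temperature Potts model in~\cite{CDIV14}, and to FK-percolation and the Potts model at all temperatures by Glazman and Manolescu~\cite{GM21}. In higher dimensions, Dobrushin~\cite{Dob72} showed that horizontal interfaces are rigid at low temperature. For $d\ge4$ this was recently extended to all $\beta>\beta_c$~\cite{JL26}. Messager and Miracle-Sol\'e~\cite{MM77} conjectured that for $d=3$ there are no other rigid interfaces: neither tilted planes, nor angles, nor corners (see the review in~\cite{Coq15}). Concerning tilted planes, Laslier and Lubetzky~\cite{LL26} obtained Gaussian free field fluctuations on the torus at sufficiently low temperature.

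Angles and corners are governed by the \emph{surface tension} $\tau$. This function is convex~\cite{MMR92}, and it describes macroscopic interfaces at all $\beta>\beta_c$~\cite{Bod99,CP00,CP01,Bod05}. Convexity alone does not force interfaces to be flat: at zero temperature $\tau$ is a multiple of the $\ell^1$ norm, and wedges and corners are ground states. What is needed is \emph{strict} convexity, that is, the sharp simplex inequality of Dobrushin and Shlosman~\cite{DS92}. It is expected to hold at all positive temperatures; see the introduction of~\cite{CP01}. In the plane it follows from the Ornstein--Zernike theory~\cite{CIV08}, which has no counterpart for surfaces. We know of no earlier proof covering all $\beta>\beta_c$ in any dimension $d\geq3$, and the aim of this paper is to give one.

The closest earlier results concern height functions, for which strict convexity was proved by Sheffield~\cite{She05} and by Lammers and Tassy~\cite{LT24}. Their proofs swap two surfaces along the level lines of their difference. Similar exchange arguments are classical for deterministic minimisers~\cite{Mat90,CGN14}. An Ising interface is not a height function. It has overhangs, it is surrounded by bubbles, and close to $\beta_c$ it is very thick, so there are no level lines to swap along.

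\subsection{Results for the surface tension}

Fix $d\ge3$ and $\beta>\beta_c(d)$. Write $\La_n=\{-n,\dots,n\}^d$, and $\partial\La$ for the outer vertex boundary of $\La\subset\bbZ^d$. For a set $E$, let $\vs^E$ be the configuration equal to $+1$ on $E$ and to $-1$ elsewhere. For $\La$ finite and $h\ge0$, let $\mu^E_{\La,h}$ be the probability measure on configurations that agree with $\vs^E$ outside $\La$, given by
\[
\mu^E_{\La,h}[\sigma]=\frac1{Z_{\La,h}(E)}\exp\Big(\beta\sum_{vw\cap\La\ne\emptyset}\sigma_v\sigma_w+h\sum_{v\in\La}\vs^E_v\sigma_v\Big).
\]
The first sum is over nearest-neighbour edges. The \emph{interface free energy} is
\[
F_{\La,h}(E)=\log Z_{\La,h}(\bbZ^d)-\log Z_{\La,h}(E),
\]
and we omit $h$ when it is zero. For $p\in\bbR^d$, set
\begin{equation}\label{eq:tau}
\tau_n(p)=\frac1{(2n+2)^d}\int_\bbR F_{\La_n}(\{v:p\cdot v<t\})\,dt,\qquad \tau(p)=\lim_{n\to\infty}\tau_n(p).
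\end{equation}
For $|p|=1$, this is the free energy per unit area of an interface with normal $p$, averaged over the position of the interface. It coincides with the usual surface tension~\cite{MMR92}, and $\tau$ is a norm since $m^*>0$~\cite{LP81}.

\begin{thm}\label{thm:main}
Let $d\ge3$ and $\beta>\beta_c$. For any linearly independent $p,p'\in\bbR^d$,
\[
\tau(p+p')<\tau(p)+\tau(p').
\]
\end{thm}

By convex duality, the theorem says that the Wulff crystal $\{x:x\cdot p\le\tau(p)\text{ for all }p\}$ has a $C^1$ boundary.

Let us sketch the proof. Suppose that $\tau$ is linear between two normals $p_1$ and $p_2$. A zigzag whose faces have width $D$ and normals alternately $p_1$ and $p_2$ is then, to leading order, as cheap as a plane. Take two zigzags out of phase, so that they cross once in each strip of width $D$. If every crossing has a positive cost, then their union and their intersection are cheaper than the plane by about $1/D$ per unit area, which is impossible.

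There are two difficulties. First, something must hold the zigzags in place, and all errors must be much smaller than $1/D$. We use a field of strength $D^{-2}$ and prove that it costs $O(D^{-1.2})$ per unit area. This requires a polynomial rate of convergence in~\eqref{eq:tau}.

Second, we must show that crossings do have a cost. As in~\cite{Aiz80,GH00,GM21} we work with two independent samples, and as in~\cite{She05} we swap clusters of their disagreement set. The cost comes from contacts between clusters pinned to opposite signs. We find such contacts without any planar topology. If a cluster at a crossing were not pinned, then swapping it would transplant a piece of interface with normal $p_2$ into a face with normal $p_1$, and such pieces are rare.

\subsection{Results for Gibbs measures}

A \emph{polyhedral cone} is a finite union of closed convex polyhedral cones with non-empty interior. It need not be convex.

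\begin{cor}\label{cor:gibbs}
Let $d\ge3$ and $\beta>\beta_c$. Let $\mu$ be a Gibbs measure and $\mathcal K\subset\bbR^d$ a non-empty polyhedral cone. Assume that, for almost every $x\in\bbR^d$,
\[
\lim_{R\to\infty}\mu[\sigma_{\lfloor Rx\rfloor}]=\begin{cases}+m^*&\text{if }x\in\mathcal K,\\-m^*&\text{otherwise.}\end{cases}
\]
Then $\mathcal K$ is a half-space or the whole space.
\end{cor}

\begin{rem}
The corollary excludes the angles and corners of~\cite{MM77} in all dimensions and at all temperatures. It does not exclude tilted planes. Theorem~\ref{thm:main} is qualitative and gives no lower bound on the curvature of $\tau$.
\end{rem}

\paragraph{Organisation of the paper.}
Section~\ref{sec:background} collects the known results that we use. Section~\ref{sec:prep} contains the quantitative estimates on free energies. The duplication argument, and with it the proof of Theorem~\ref{thm:main}, is in Section~\ref{sec:dup}. Corollary~\ref{cor:gibbs} is proved in Section~\ref{sec:gibbs}.

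\section{Background}\label{sec:background}

Distances are in the supremum norm. Constants $c,C>0$ may change from line to line, and they never depend on the scales.

\subsection{FK-percolation and the Edwards--Sokal coupling}

Write $\phi^\xi_\La$ for the FK-percolation measure with cluster-weight $2$ and edge-intensity $1-e^{-2\beta}$ on the edges meeting $\La$. Here $\xi$ is the boundary condition, with $0$ for free and $1$ for wired. The infinite-volume measure $\phi$ is unique~\cite{Bod06}, and $\phi[0\leftrightarrow\infty]=m^*$. We use positive association, comparison between boundary conditions, the spatial Markov property and finite energy~\cite{Gri06}.

In the Edwards--Sokal coupling $(\omega,\sigma)$ for $\mu^E_{\La,h}$, each $v\in\La$ is joined by an extra edge of intensity $1-e^{-2h}$ to a ghost vertex with spin $\vs^E_v$. The ghosts and the vertices of $\partial\La$ are called \emph{sources}. Given $\sigma$, the edges whose endpoints have equal spins are open independently. Given $\omega$, the clusters containing no source have independent uniform spins. Let $\phi^1_{\La,h}$ be the FK measure in which all sources are wired. Then
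\begin{equation}\label{eq:ES}
e^{-F_{\La,h}(E)}=\phi^1_{\La,h}[\text{no open path joins two sources of opposite spins}],
\end{equation}
and the law of $\omega$ is $\phi^1_{\La,h}$ conditioned on this event. The same holds when $h$ depends on the site.

\subsection{Interface free energies}

\paragraph{Monotonicity and gluing.}
By~\eqref{eq:ES}, $F$ is non-negative and increasing in the strength of the field at each site. Let $Q_1,Q_2,\dots\subset\La$ be disjoint and non-adjacent. Sending the field to infinity outside these sets gives
\begin{equation}\tag{Glue}\label{eq:glue}
F_{\La,h}(E)\le\sum_iF_{Q_i,h}(E)+2\beta\,\#\{\text{edges from $E$ to $E^c$ that meet $\La$ but no $Q_i$}\}.
\end{equation}
When $h=0$, $F_\La(E)$ depends only on $E\cap\partial\La$. It vanishes if this set is empty or full, and it changes by at most $C$ when one boundary spin is flipped.

Tiling a large cube with translates of $\La_n$ of period $2n+2$ and using~\eqref{eq:glue}, we see that the limit in~\eqref{eq:tau} exists and that
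\begin{equation}\label{eq:subadd}
\tau(p)\le\tau_n(p)+C|p|/n.
\end{equation}

\paragraph{Convexity.}
The four functions theorem gives
\[
F(E\cup E')+F(E\cap E')\le F(E)+F(E')
\]
for $F=F_{\La,h}$; see also~\eqref{eq:Delta}. By Lov\'asz's theorem on submodular functions~\cite{Lov83}, any random set $\bE$ satisfies
\begin{equation}\tag{Conv}\label{eq:conv}
\int_0^1F(\{v:\bbP[v\in\bE]>t\})\,dt\le\bbE[F(\bE)].
\end{equation}
By the same theorem, the functional $J_n(f)=\int F_{\La_n}(\{f>t\})\,dt$ is convex and positively homogeneous. It is invariant under adding constants to $f$, and
\[
|J_n(f)-J_n(g)|\le C\sum_{y\in\partial\La_n}|f(y)-g(y)|.
\]
In particular $\tau_n$ is convex, positively homogeneous and Lipschitz, uniformly in $n$.

\subsection{Mixing and coarse graining}

\paragraph{Mixing.}
Duminil-Copin, Goswami and Raoufi proved that truncated two-point functions in the plus state decay exponentially~\cite[Thm.~1.1]{DGR20}. They also proved that $\phi$ has the ratio weak mixing property of Alexander~\cite{Ale98}; see Corollary~1.4 of~\cite{DGR20} and the paragraph preceding it. This property states that, for events $A,B$ depending on edge sets $S,S'$,
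\[
\Big|\frac{\phi[A\cap B]}{\phi[A]\phi[B]}-1\Big|\le C\sum_{f\in S,\,f'\in S'}e^{-c\,\dist(f,f')}
\]
whenever the right-hand side is less than $1$. Consequently, for $n$ large, $\ell\ge\log^2n$, any $\xi$ and any decreasing event $A$ depending on the edges of $\La_{n-\ell}$,
\begin{equation}\tag{Mix}\label{eq:mix}
\phi^\xi_{\La_n}[A]\le4\,\phi^1_{\La_n}[A].
\end{equation}
Let $Y_v$ be the indicator that $v$ is connected to a vertex at distance $\ell$ from $v$. The radii of finite clusters have exponential tails (see~\cite{DGR20}), so
\begin{equation}\label{eq:Y}
\big|\phi^\xi_{\La_{2\ell}}[Y_0]-m^*\big|\le Ce^{-c\ell}.
\end{equation}

\paragraph{Good blocks.}
Let $\ell$ be a large even square. For $y\in\ell\bbZ^d$, call $y+\La_\ell$ a \emph{block} and $y+[-\ell/2,\ell/2)^d$ its \emph{cell}. A block is \emph{good} if the restriction of $\omega$ to it has a cluster, called the \emph{giant}, which
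\begin{itemize}
\item touches all faces of the block,
\item contains every open path of the block of diameter at least $\sqrt\ell$,
\item occupies a fraction of the cell that is within $m^*/100$ of $m^*$.
\end{itemize}
Otherwise the block is \emph{bad}. The giants of nearest-neighbour good blocks intersect. For any $\xi$,
\[
\phi^\xi_{\La_{2\ell}}[\La_\ell\text{ is bad}]\le e^{-c\sqrt\ell}.
\]
For the first two conditions, this is Pisztora's estimate~\cite[Thm.~3.1]{Pis96}, valid for all $\beta>\beta_c$ by~\cite{Bod05}. For the third, apply~\eqref{eq:Y} at scale $\sqrt\ell$ and Azuma's inequality.

Say that a measure is \emph{locally FK} on a region if, for each box in the region, the conditional law of its edges given all other edges is a mixture of measures $\phi^\xi$. Under such a measure,
\begin{equation}\label{eq:bad}
\text{any $b$ given blocks in the interior of the region are all bad with probability at most }e^{-cb\sqrt\ell}.
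\end{equation}

\section{Surface tension: preparation}\label{sec:prep}

\subsection{Local cost of an interface}

Let $\omega$ be a percolation configuration. Let $\sigma$ be a spin configuration taking equal values at the endpoints of each open edge. The \emph{colour} of a good block is the spin of its giant.

Fix scales $\ell\le r\le n\le m$, where $\ell$ is an even square of order $\log^3n$ and $s=r/\ell$ is an integer. Partition $\bbZ^d$ into \emph{$r$-cubes}, each made of $s^d$ cells. We use the following notions.
\begin{itemize}
\item The \emph{coarse set} $\bE$ is the union of the $r$-cubes in which at least half of the good blocks have colour $+$.
\item A block is \emph{defective} if it is bad, or if its colour differs from $\vs^\bE$ at one of its vertices.
\item An $r$-cube is \emph{active} if it contains, together with its $3^d-1$ neighbours, at least $s^{d-1}/\ell$ bad blocks.
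\end{itemize}

Good blocks of opposite colours are never nearest neighbours. The isoperimetric inequality in a box therefore has two consequences.
\begin{itemize}
\item[(I1)] In each $r$-cube, the number of blocks that are bad or have the minority colour is at most $Cs$ times the number of bad blocks.
\item[(I2)] If two $r$-cubes share a face and exactly one of them belongs to $\bE$, then both are active.
\end{itemize}
Let $\rho$ be the convolution of the uniform measure on $\La_m$ with itself. Set
\[
S=\1_\bE*\rho,\qquad a(v)=\big(S(v)-S(v+e_i)\big)_{i\le d},
\]
where $e_1,\dots,e_d$ is the canonical basis. Thus $a$ is the smoothed outward normal of $\bE$.

The next proposition is a quantitative form of the large deviation upper bound of~\cite{Bod99,CP00}.

\begin{prop}\label{prop:local}
There is a constant $C_0$ such that the following holds for $n$ large. Let $\Omega\subset\bbZ^d$ be finite and assume that
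\[
\eps:=\ell^{C_0}\Big(\frac rn+\frac nm+\frac{\log(m|\Omega|)}{r^{d-1}}\Big)\le1.
\]
Assume that the law of $\omega$ is at most $e^K$ times a probability measure that is locally FK within distance $100m$ of $\Omega$, where $K\ge1$. Let $A$ be the number of active $r$-cubes within distance $20m$ of $\Omega$. Then
\[
\bbE[A]\le\ell^CK/r^{d-1}\qquad\text{and}\qquad\bbE\Big[\sum_{v\in\Omega}\tau_n(a(v))\Big]\le(1+\eps)K.
\]
The second bound also holds with $\tau$ in place of $\tau_n$.
\end{prop}

By (I2), at most $Cr^{d-1}A$ edges near $\Omega$ join $\bE$ to $\bE^c$. The first bound therefore implies, with sums over the $10m$-neighbourhood of $\Omega$,
\begin{equation}\label{eq:smooth}
\bbE\sum|a|\le\ell^CK,\qquad\bbE\sum|S-\1_\bE|\le\ell^CmK,\qquad\bbE\sum|\nabla^2S|\le\ell^CK/m.
\end{equation}
Here $\nabla^2S$ stands for the second differences of $S$.

\begin{proof}
\textbf{Step 1: bad blocks.}
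Let $\mathbf b$ be the number of bad blocks within distance $10n$ of the $A$ active cubes. By definition, $A\le C\ell\,\mathbf b/s^{d-1}$. Suppose that $\mathbf b=b\geq1$. Since $\eps\le1$, there are at most $e^b$ choices for the set of active cubes. There are then at most $n^{Cb}$ choices for the bad blocks. As $\sqrt\ell\gg\log n$, \eqref{eq:bad} gives $\bbP[\mathbf b=b]\le e^{K-b}$.

Hence $\bbE[\mathbf b]\le CK$, and the bound on $A$ follows. By (I1) and (I2), the expected number of defective blocks within distance $5n$ of the active cubes, and within distance $10m$ of $\Omega$, is at most $CrK$.

\smallskip\noindent\textbf{Step 2: one cube.}
Let $Q=v+\La_n$ and $Q^-=v+\La_{n-\ell}$. Call $(Q\cup\partial Q)\setminus(v+\La_{n-5\ell})$ the \emph{shell} of $Q$. Let $T_Q$ be the set of edges that meet $Q$ and lie in a defective block meeting the shell.

For deterministic $E$ and $T$, define the event $\mathcal A_Q(E,T)$ as follows. Close the edges of $T$ and open all other edges outside $Q^-$; then no open path of edges meeting $Q$ joins $\partial Q\cap E$ to $\partial Q\setminus E$. This event is decreasing and depends only on $Q^-$. By~\eqref{eq:mix}, finite energy and~\eqref{eq:ES}, for any $\xi$,
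\begin{equation}\label{eq:onecube}
\phi^\xi_Q[\mathcal A_Q(E,T)]\le4\,C^{|T|}e^{-F_Q(E)}.
\end{equation}

We claim that $\omega\in\mathcal A_Q(\bE,T_Q)$. Suppose that a forbidden path exists. Every edge of the shell joining $\bE$ to $\bE^c$ belongs to $T_Q$, so $\vs^\bE$ is constant on each portion of the path in the shell. Hence some $\omega$-open subpath in $Q^-$ joins a boundary vertex of $Q^-$ in $\bE$ to one in $\bE^c$, and this subpath leaves the shell.

The subpath avoids $T_Q$, so its first piece of diameter $\sqrt\ell$ lies in a block that is not defective. This piece belongs to the giant of the block, and so it has spin $+$. In the same way the last piece has spin $-$. This is impossible for an open path.

\smallskip\noindent\textbf{Step 3: many cubes.}
Fix a coset of $(2n+2)\bbZ^d$. Consider the cubes $Q=v+\La_n$ with $v$ in this coset and within distance $2m$ of $\Omega$. \emph{Select} $Q$ if $\vs^\bE$ is not constant on $v+\La_{n+1}$. By (I2), at most $CA$ cubes are selected. The other cubes have $F_Q(\bE)=0$.

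Let $\mathcal L$ record the active $r$-cubes, the values of $\vs^\bE$ on them, and the defective blocks meeting the shells of selected cubes. By (I2), $\mathcal L$ determines the selected cubes, and also $\bE\cap\partial Q$ and $T_Q$ for each of them. The cubes have disjoint edge sets. So Step 2 gives, for each value $l$ of $\mathcal L$,
\[
\bbP[\mathcal L=l]\le e^K\prod_{Q\text{ selected}}4\,C^{|T_Q|}e^{-F_Q(\bE)}.
\]
Take logarithms and expectations. With $\mathrm{Ent}$ denoting the Shannon entropy,
\[
\bbE\sum_QF_Q(\bE)\le K+\mathrm{Ent}(\mathcal L)+C\,\bbE\Big[A+\sum_{Q\text{ selected}}|T_Q|\Big].
\]
Recording an active cube costs at most $C\log(m|\Omega|)$ in entropy. Recording a defective block in a given shell costs at most $C\log n$.

Now average over the coset. A given block meets a shell for a fraction at most $C\ell/n$ of the cosets. By Step 1, and for $C_0$ large,
\begin{equation}\label{eq:many}
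(2n+2)^{-d}\,\bbE\sum_{v:\,\dist(v,\Omega)\le2m}F_{v+\La_n}(\bE)\le(1+\eps/3)K.
\end{equation}

\smallskip\noindent\textbf{Step 4: convexity.}
By~\eqref{eq:conv} and the Lipschitz bound on $J_n$,
\begin{align*}
\sum_y\rho(y)F_{v+y+\La_n}(\bE)&\ge J_n(S(v+\cdot))\\
&\ge(2n+2)^d\tau_n(a(v))-C\sum_{y\in\partial\La_n}|S(v+y)-S(v)+y\cdot a(v)|.
\end{align*}
Each term of the last sum is bounded by $Cn^2$ second differences of $S$. Sum over $v\in\Omega$. By~\eqref{eq:smooth}, the expected total error is at most $n^{d+1}\ell^CK/m$. Together with~\eqref{eq:many}, this proves the bound for $\tau_n$. The bound for $\tau$ follows from~\eqref{eq:subadd} and~\eqref{eq:smooth}.
\end{proof}

\subsection{Rate of convergence}

\begin{prop}\label{prop:rate}
For all $p\in\bbR^d$ and $n\ge1$, we have $\tau_n(p)\le\tau(p)+C|p|\,n^{-0.6}$.
\end{prop}

\begin{proof}
Let $|p|=1$ and $M=n^3$. It suffices to show that $\tau_n(p)\le\tau_M(p)+n^{-0.6}$ for $n$ large, and to iterate.

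Take $m=n^2$ and $r$ of order $n^{1/3}$. Set $\Omega=\La_{M+10m}$ and $\La'=\La_{M+200m}$. Then $\eps\le\ell^Cn^{-2/3}$.

Let $H=H_t=\{p\cdot v<t\}$, where the plane $\{p\cdot v=t\}$ meets the convex hull of $\La'$. Let $\mathcal D$ be the event that no open path in $\La'$ joins $H\setminus\La_M$ to $H^c\setminus\La_M$. Let $N_t$ be the number of edges of $\La'\setminus\La_M$ from $H$ to $H^c$. By~\eqref{eq:ES}, comparison between boundary conditions and finite energy,
\[
\phi[\mathcal D]\ge e^{-K_t},\qquad K_t=F_{\La_M}(H_t)+CN_t+1.
\]
Note that $K_t\le CM^{d-1}$ and $\int N_t\,dt\le CmM^{d-1}$.

Sample $\omega$ from $\phi[\,\cdot\,|\mathcal D]$. Give spin $+$ to the clusters in $\La'$ that meet $H\setminus\La_M$, and spin $-$ to the others. Then $\sigma=\vs^H$ on $\La'\setminus\La_M$. By Proposition~\ref{prop:local} and the subadditivity of $\tau_n$,
\[
\bbE\Big[\tau_n\Big(\sum_{v\in\Omega}a(v)\Big)\Big]\le(1+\eps)K_t.
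\]

Define $a^H$ in the same way as $a$, with $H$ in place of $\bE$. The sum $\sum_\Omega a$ telescopes, and involves only the values of $S$ on the faces of $\Omega$. Near these faces, $\bE$ agrees with $H$ except on $r$-cubes that are active or within distance $\ell$ of the plane. Changing $\bE$ at one vertex changes the sum by at most $C/m$. Integrating over $t$, whose range has length $CM$, we find
\[
\int\bbE\Big|\sum_\Omega a-\sum_\Omega a^{H_t}\Big|\,dt\le\ell^C\frac rm\,M^d+CrM^{d-1}.
\]
Finally, $\int\sum_\Omega a^{H_t}\,dt=|\Omega|\,p$. The convexity and the Lipschitz property of $\tau_n$ now give
\[
\tau_n(p)\le\tau_M(p)+C\eps+Cm/M+\ell^Cr/m\le\tau_M(p)+n^{-0.6}.\qedhere
\]
\end{proof}

\subsection{Cost of a weak field}

From now on $D$ is a large integer, and
\[
h=D^{-2},\qquad N=D^2.
\]
A field that follows a plane has a cost, because it suppresses the fluctuations of the interface. We first let the field follow the interface. It will be straightened by convexity in Lemma~\ref{lem:prism}.

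\begin{prop}\label{prop:field}
For $D$ large and any half-space $H$, there is a set $E$, equal to $H$ outside $\La_N$, such that
\[
F_{\La_N,h}(E)\le F_{\La_N}(H)+D^{-1.3}N^{d-1}.
\]
\end{prop}

\begin{proof}
Let $(\omega,\sigma)$ be the Edwards--Sokal coupling for $\mu^H_{\La_N}$. Take $\ell$ of order $\log^3N$ and $r$ of order $D^{2/3}$. Let $\bE$ be the coarse set on the $r$-cubes at distance at least $5r$ from $\partial\La_N$, and let $\bE=H$ elsewhere.

The law of $\omega$ is at most $e^{CN^{d-1}}\phi^1_{\La_N}$. By~\eqref{eq:bad} and a union bound, the expected number of bad blocks at distance at least $r$ from $\partial\La_N$ is at most $CN^{d-1}$. By (I2),
\[
\mathrm{Ent}(\bE)\le\ell^CN^{d-1}/r^{d-1}.
\]

For each value $E$ of $\bE$, restrict the expectation in $Z_{\La_N,h}(E)/Z_{\La_N}(H)=\bbE[\exp(h\sum\vs_v^E\sigma_v)]$ to the event $\{\bE=E\}$, and apply Jensen's inequality. Averaging over $E$ gives
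\begin{equation}\label{eq:jensen}
\bbE[F_{\La_N,h}(\bE)]\le F_{\La_N}(H)+\mathrm{Ent}(\bE)-h\,\bbE\sum_{v\in\La_N}\vs_v^\bE\sigma_v+\log\mu^{\bbZ^d}_{\La_N}\big[e^{h\sum\sigma_v}\big].
\end{equation}

We bound the last term first. By the GHS inequality~\cite{GHS70}, positive fields and plus boundary conditions decrease truncated two-point functions. Those of the plus state are summable. With~\eqref{eq:Y} for the first-order term, the last term in~\eqref{eq:jensen} is at most
\[
hm^*|\La_N|+ChN^{d-1}+Ch^2N^d.
\]

Next, let $v$ be at distance at least $10r$ from $\partial\La_N$. The set $\bE$ is determined by $\omega$ and the spins of the clusters of diameter at least $2\ell$. Therefore
\[
\bbE[\vs^\bE_v\sigma_v]=\bbE[\vs^\bE_v\sigma_vY_v]\ge\bbE[Y_v]-2\,\bbP[v\text{ lies in the cell of a defective block}].
\]
Condition on the edges outside $v+\La_{2\ell}$. Unless they connect this box to sources of both signs, the conditioning in~\eqref{eq:ES} imposes nothing inside the box, and~\eqref{eq:Y} applies. If they do connect it to sources of both signs, there is a bad block within distance $5\ell$ of $v$. Summing over $v$, and using (I1) and (I2), we obtain
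\[
\bbE\sum_{v\in\La_N}\vs^\bE_v\sigma_v\ge m^*|\La_N|-\ell^CrN^{d-1}.
\]

The total error in~\eqref{eq:jensen} is thus at most
\[
\big(\ell^Cr^{-(d-1)}+\ell^Chr+Ch^2N\big)N^{d-1}\le\ell^CD^{-4/3}N^{d-1},
\]
where we used $d\ge3$. Some value of $\bE$ does at least as well as the average.
\end{proof}

\section{Surface tension: duplication argument}\label{sec:dup}

Assume that Theorem~\ref{thm:main} fails. Then there is $b\in\bbR^d$ such that
\[
\psi(a):=\tau(a)-b\cdot a\ge0\quad\text{for all }a\in\bbR^d,
\]
and the convex cone $\mathcal C=\{\psi=0\}$ has dimension at least two. The base $\mathcal C\cap\{\tau=1\}$ is compact and convex, and it is not a point. By Straszewicz's theorem it has two exposed points. We may therefore fix linearly independent $p_1,p_2\in\mathcal C$ and vectors $b_1,b_2$ such that $b_i\cdot a\ge0$ on $\mathcal C$, with equality only on the ray of $p_i$.

Choose a primitive vector $e\in\bbZ^d$ whose direction is close to that of $b$, so that $p_i\cdot e>0$. Normalise so that $p_1\cdot e=p_2\cdot e=1$, and set $p=(p_1+p_2)/2$. Then
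\[
2\tau(p)=\tau(p_1)+\tau(p_2).
\]
Constants may now depend on these choices, and $o(\cdot)$ refers to $D\to\infty$.

\subsection{Zigzags}

Complete $e$ to a basis $g_1,\dots,g_{d-1},e$ of $\bbZ^d$. With $L=D^{10}$, consider the prism
\[
\Pi=\Big\{\sum_ix_ig_i+ze:\ x_i\in\{0,\dots,L-1\},\ z\in\bbZ\Big\}.
\]
It consists of $L^{d-1}$ \emph{columns}, that is, cosets of $\bbZ e$.

Suppose that a set $E$ contains the far bottom of each column and avoids its far top. Define $F(E)=F_{\Pi,h}(E)$ and $\mu^E=\mu^E_{\Pi,h}$ as limits along the truncations $\{|z|\le T\}$ of $\Pi$. The first limit exists by~\eqref{eq:glue}. The second exists because the system is one-dimensional. Both are compatible with translation by $e$.

Arguments involving $\omega$ are carried out in a truncation. Their conclusions involve only free energies and finitely many spins, so they pass to the limit.

\begin{lem}\label{lem:prism}
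\begin{itemize}
\item[(i)] If $E$ agrees with $\{p\cdot v<0\}$ outside $\{|p\cdot v|\le CD\}$, then
\[
F(E)\ge F_{\Pi,0}(E)\ge(\tau(p)-CD/L)L^{d-1}.
\]
\item[(ii)] For $i=1,2$, there is $t_i\in[0,1)$ such that
\[
F(\{p_i\cdot v<t_i\})\le(\tau(p_i)+CD^{-1.2})L^{d-1}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Replacing $E$ by $H=\{p\cdot v<0\}$ changes $F_{\Pi,0}$ by at most $CDL^{d-2}$. Fix a truncation $\Pi'$ of $\Pi$. Consider the section of a very large cube by a plane with normal $p$. Up to a boundary layer, it can be tiled by non-adjacent translates of $\Pi'$ with gaps of bounded width. We place each translate so that the plane cuts it within one unit of the position of $H$. Then~\eqref{eq:glue} and~\eqref{eq:tau} give
\[
\tau(p)L^{d-1}\le F_{\Pi'}(H)+CL^{d-2}.
\]

(ii) Let $H_t=\{p_i\cdot v<t\}$. Let $E_t$ be the set that Proposition~\ref{prop:field} associates with $H_t$; take $E_t=H_t$ if $\vs^{H_t}$ is constant on $\La_{N+1}$.

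Choose a uniform coset of $(2N+2)\bbZ^d$. For each $v$ in this coset, replace $H_t$ inside $v+\La_N$ by $v+E_{t-p_i\cdot v}$. Call the resulting random set $\bE_t$. Let $\bE$ be $\bE_t$ with $t$ uniform in $[0,1)$.

Apply~\eqref{eq:glue} with those cubes $v+\La_N$ that are contained in $\Pi$. The walls between cubes cost $C/N$ per column on average. The cubes that straddle the boundary of $\Pi$ cost at most $CN^2/L$ per column. By Propositions~\ref{prop:rate} and~\ref{prop:field},
\[
\frac{\bbE[F(\bE)]}{L^{d-1}}\le\tau_N(p_i)+CD^{-1.3}+\frac CN+\frac{CN^2}L\le\tau(p_i)+CD^{-1.2}.
\]

By construction, $\bbP[v\in\bE_t]=g(t-p_i\cdot v)$ for a function $g$ that equals $1$ above $CN$ and $0$ below $-CN$. Hence
\[
f(v):=\sum_{|j|\le M}\bbP[v\in\bE+je]=\int_{-M}^{M+1}g(u-p_i\cdot v)\,du
\]
is a non-increasing function of $p_i\cdot v$. It equals a constant minus $p_i\cdot v$ when $|p_i\cdot v|\le M-CN$. So the level sets of $f$ include the half-spaces $H_t$ with $|t|<M-CN$.

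Apply~\eqref{eq:conv} to $\bE+je$ with $j$ uniform in $\{-M,\dots,M\}$, and let $M\to\infty$. Since $F\ge0$, this yields $\int_0^1F(H_t)\,dt\le\bbE[F(\bE)]$.
\end{proof}

Set $\alpha_i(v)=p_i\cdot v-t_i$ and $y=\alpha_1-\alpha_2$. The function $y$ is constant on columns. Define the \emph{zigzags}
\[
\sZ_j=\{v:\lfloor\alpha_1(v)/D\rfloor+\lfloor\alpha_2(v)/D\rfloor<j\},\qquad\text{so that }\sZ_{j+2}=\sZ_j+De.
\]
The boundaries of $\sZ_1$ and $\sZ_2$ lie in $\{0\le p\cdot v\le2D\}$. Their faces have normals alternately $p_1$ and $p_2$. On the strips $\{y\in(0,D)+2D\bbZ\}$, the face of $\sZ_i$ has normal $p_i$. For instance, on $\{0<y<D\}$ we have $\sZ_i=\{\alpha_i<D\}$.

Apply~\eqref{eq:conv} to a uniform member of the family $\{\alpha_i<jD\}$, with $i\in\{1,2\}$ and $|j|\le M$. On $\Pi\cup\partial\Pi$, all but $CL$ of the resulting level sets are zigzags. Letting $M\to\infty$ and using Lemma~\ref{lem:prism}(ii), we get
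\[
F(\sZ_1)+F(\sZ_2)\le(2\tau(p)+CD^{-1.2})L^{d-1}.
\]
By Lemma~\ref{lem:prism}(i), it follows that
\begin{equation}\label{eq:zigzag}
F(\sZ_i)\le(\tau(p)+CD^{-1.2})L^{d-1},\qquad i=1,2.
\end{equation}

For $|j|\le10D$, define the \emph{crossing cost}
\[
\Delta_j=F(\sZ_1)+F(\sZ_2)-F\big(\sZ_1\cup(\sZ_2-je)\big)-F\big(\sZ_1\cap(\sZ_2-je)\big).
\]

\begin{prop}\label{prop:cross}
We have $\sum_{|j|\le10D}\Delta_j\ge D^{-o(1)}L^{d-1}$.
\end{prop}

This proposition implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:zigzag} and Lemma~\ref{lem:prism}(i), $\Delta_j\le CD^{-1.2}L^{d-1}$ for each $j$. Hence $\sum_j\Delta_j\le CD^{-0.2}L^{d-1}$. For $D$ large, this contradicts Proposition~\ref{prop:cross}.
\end{proof}

The rest of the section proves Proposition~\ref{prop:cross}.

\subsection{The faces of a zigzag are straight}

Choose integers $r,n,m,k$ of orders
\[
(\log D)^{0.6},\qquad(\log D)^{0.7},\qquad(\log D)^{0.8},\qquad(\log D)^{0.9}.
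\]
Then $\ell$ has order $(\log\log D)^3$. These scales are large enough that the bulk has essentially no bubble of size $r$. They are small enough that a local surgery costs only $e^{-Ck}=D^{-o(1)}$.

Let $X(v)$ be the average of $\sigma$ over $v+\La_r$. Define the \emph{label} $\la(v)$ to be $\pm$ if $|X(v)\mp m^*|\le m^*/10$, and $0$ otherwise. For each fixed $\gamma>0$, for $D$ large and $v$ at distance at least $D$ from $\Pi^c$,
\begin{equation}\label{eq:super}
\mu^E[\,|X(v)|>m^*+\gamma\,]\le e^{-c(\gamma)r^d}.
\end{equation}
To see this, split $v+\La_r$ into boxes of a large fixed size. Given its exterior, each box has mean magnetisation at most $m^*+\gamma/2$ in absolute value, by monotonicity and because $h\to0$. Then apply Azuma's inequality. The bound~\eqref{eq:super} is smaller than any power of $1/D$.

For $j=1,\dots,5$, set
\begin{align*}
\Omega_j&=\{v\in\Pi:\ \dist(v,\Pi^c)\ge jD,\ |p\cdot v|\le(10-j)D\},\\
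U_j&=\{v\in\Omega_j:\ y(v)\in[jD/20,\,D-jD/20]+2D\bbZ\}.
\end{align*}

\begin{lem}\label{lem:straight}
Let $i\in\{1,2\}$ and fix $w\in\bbZ^d$. Under $\mu^{\sZ_i}$,
\begin{itemize}
\item[(a)] $\bbE\,\#\{v\in U_4:\la(v)\ne\vs^{\sZ_i}_v\}=o(DL^{d-1})$;
\item[(b)] $\bbE\,\#\{v\in U_4:\la(v)\ne-,\ \la(v+kw)\ne+\}=O(kL^{d-1})$;
\item[(c)] if $p_i\cdot w>0$, then $\bbE\,\#\{v\in U_4:\la(v)\ne+,\ \la(v+kw)\ne-\}=o(kL^{d-1})$.
\end{itemize}
\end{lem}

We call the event in (c) an \emph{inversion}. It says that the plus phase is found above the minus phase, as seen from the normal $p_i$.

\begin{proof}
Write $\sZ=\sZ_i$, $\vs=\vs^\sZ$ and $\Omega=\Omega_1$.

\smallskip\noindent\textbf{Step 1: the coarse set.}
Switch off the field within distance $100m$ of $\Omega$. This changes the measure by a factor at most $e^{ChDL^{d-1}}$, and it does not increase $F(\sZ)$. By~\eqref{eq:ES} and~\eqref{eq:zigzag}, Proposition~\ref{prop:local} applies to the lattice edges of $\omega$, with $K=(\tau(p)+o(1))L^{d-1}$ and $\eps=o(1)$. Hence
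\begin{equation}\label{eq:energy}
\bbE\sum_\Omega\tau(a)\le(\tau(p)+o(1))L^{d-1}.
\end{equation}
In particular, $\bbE\sum_\Omega|a|\le CL^{d-1}$.

Given the lattice edges, the clusters of diameter less than $\sqrt\ell$ near $\Omega$ have independent spins, with means $O(h\ell^d)$. By Hoeffding's inequality, their contribution to $X(v)$ exceeds $m^*/100$ in absolute value with probability at most $\exp(-cr^d/\ell^d)$. Suppose that this does not happen, and that no active cube is within distance $5r$ of $v$. Then (I1), (I2) and the definition of good blocks give $\la(v)=\vs^\bE_v$. Therefore
\begin{equation}\label{eq:labels}
\bbE\,\#\{v\in\Omega:\la(v)\ne\vs_v^\bE\}\le\ell^CrL^{d-1}=o(kL^{d-1}).
\end{equation}

\smallskip\noindent\textbf{Step 2: confinement.}
Let $F'$ be the free energy of $\sZ$ with the field switched off in $\Omega$. We apply Jensen's inequality twice. Switching off the field multiplies the partition function of $\sZ$ by at least $\exp(-h\sum_\Omega\bbE[\vs_v\sigma_v])$. Switching it back on multiplies the all-plus partition function by at least $\exp(hm^*|\Omega|)$. Thus
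\[
h\sum_{v\in\Omega}(m^*-\bbE[\vs_v\sigma_v])\le F(\sZ)-F'\le F(\sZ)-F_{\Pi,0}(\sZ)\le CD^{-1.2}L^{d-1}.
\]
Replacing $\sigma_v$ by $X(v)$ changes the sum by $O(rL^{d-1})$. Since $h=D^{-2}$,
\[
\sum_{v\in\Omega}\bbE[m^*-\vs_vX(v)]\le CD^{0.8}L^{d-1}.
\]
By~\eqref{eq:super}, $\bbE[(\vs_vX(v)-m^*)_+]=o(1)$ uniformly in $v$. So the expected number of $v\in\Omega$ with $\vs_vX(v)\le0$ is $o(DL^{d-1})$. Together with~\eqref{eq:labels}, this proves (a). Using~\eqref{eq:smooth}, it also gives
\[
\bbE\sum_\Omega|S-\1_\sZ|=o(DL^{d-1}).
\]

\smallskip\noindent\textbf{Step 3: local normals.}
Let $\chi:\bbR^d\to[0,1]$ be a smooth function supported in the interior of the region that defines $\Omega$, with $|\nabla\chi|\le C/D$ and $|\nabla^2\chi|\le C/D^2$. By summation by parts and Step 2,
\begin{equation}\label{eq:test}
\bbE\sum_v\chi(v)a(v)=\int_{\partial\sZ}\chi\,\nu+o(L^{d-1}).
\end{equation}
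Here $\sZ$ is viewed as a subset of $\bbR^d$, and $\nu$ is its outward unit normal. On a face with normal $p_j$, the integral of $\nu$ is $p_j$ per column.

First take $\chi=1$ on $\Omega_2$. The right-hand side of~\eqref{eq:test} is then $(p+o(1))L^{d-1}$. Since $b\cdot p=\tau(p)$, \eqref{eq:energy} gives
\begin{equation}\label{eq:psi}
\bbE\sum_{\Omega_2}\psi(a)=o(L^{d-1}).
\end{equation}
Next take $\chi=1$ on $U_3$, supported in $U_2$. On its support the faces of $\sZ$ have normal $p_i$. As $b_i\cdot p_i=0$, we get
\[
\bbE\sum\chi\;b_i\cdot a=o(L^{d-1}).
\]

Now let $p_i\cdot w>0$ and $\gamma>0$. There exist $K_1,K_2$ such that
\[
(-w\cdot a)_+\le\gamma|a|+K_1\,b_i\cdot a+K_2\,\psi(a)\qquad\text{for all }a\in\bbR^d.
\]
Indeed, by homogeneity we may assume $|a|=1$. On $\mathcal C$, the inequality is strict for $K_1$ large, because $b_i\cdot a$ vanishes only on the ray of $p_i$. It then holds in a neighbourhood of $\mathcal C$. Outside this neighbourhood, $\psi$ is bounded away from zero, and we take $K_2$ large.

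Multiply the inequality by $\chi$, sum over $v$ and use~\eqref{eq:psi}. Since $\gamma$ is arbitrary,
\begin{equation}\label{eq:mono}
\bbE\sum_{U_3}(-w\cdot a)_+=o(L^{d-1}).
\end{equation}

\smallskip\noindent\textbf{Step 4: conclusion.}
By~\eqref{eq:labels}, up to an error $o(kL^{d-1})$, the quantity in (c) is
\[
\bbE\sum_{v\in U_4}\big(\1_\bE(v+kw)-\1_\bE(v)\big)_+.
\]
By~\eqref{eq:smooth}, we may replace $\1_\bE$ by $S$, with an error $\ell^CmL^{d-1}=o(kL^{d-1})$. The increment of $S$ along $kw$ is a sum of $k$ increments along $w$. Each of these equals $-w\cdot a$, up to second differences of $S$. So (c) follows from~\eqref{eq:mono} and~\eqref{eq:smooth}. The same argument, with the bound $\bbE\sum_\Omega|a|\le CL^{d-1}$ in place of~\eqref{eq:mono}, proves (b).
\end{proof}

\subsection{Contacts in the duplicated system}

Fix $j$ and set $E=\sZ_1$, $E'=\sZ_2-je$. Let $\sigma^1$ and $\sigma^2$ be independent, with laws $\mu^E$ and $\mu^{E'}$. Put
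\[
\mathsf s=(\sigma^1+\sigma^2)/2,\qquad\mathsf t=(\sigma^1-\sigma^2)/2.
\]
Given $\mathsf s$, the field $\mathsf t$ is an Ising model on $\{\mathsf s=0\}$ at inverse temperature $2\beta$. Its boundary condition is $\vs^{\mathsf t}=(\vs^E-\vs^{E'})/2$, and its magnetic field is $2h\vs^{\mathsf t}$.

Let $\omega$ now denote the Edwards--Sokal configuration of $\mathsf t$. Its lattice edges have intensity $q=1-e^{-4\beta}$. Let $\mathsf C^+$ and $\mathsf C^-$ be the sets of vertices connected to a source of sign $+$ and $-$, respectively. A \emph{contact} is a lattice edge with one endpoint in each of these sets.

Let $\bbQ$ be the law of $(\mathsf s,\mathsf t,\omega)$ for the pair $(E\cup E',E\cap E')$. This pair differs from $(E,E')$ only in that $\vs^{\mathsf t}$ is replaced by $|\vs^{\mathsf t}|$. Under $\bbQ$, we keep the original signs as names for the two kinds of sources. Let $\mathcal D$ be the event that sources of different kinds are not connected. Applying~\eqref{eq:ES} for each value of $\mathsf s$, we find
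\begin{equation}\label{eq:Delta}
\bbQ[\mathcal D]=e^{-\Delta_j}.
\end{equation}
Moreover, the law of $(\mathsf s,\omega)$ for the original pair is its law under $\bbQ[\,\cdot\,|\mathcal D]$.

The next lemma is a variant of the fluctuation argument of Aizenman, Kesten and Newman~\cite{AKN87}.

\begin{lem}\label{lem:contact}
Let $\mathcal F$ be a set of lattice edges that is a function of $\mathsf s$. Then
\[
\bbE[\#\{\text{contacts in }\mathcal F\}]^2\le\frac{\Delta_j\,\bbE|\mathcal F|}{2q^2}.
\]
\end{lem}

\begin{proof}
Set
\[
W=\sum_{vw\in\mathcal F}\big(q\,\1_{\{\mathsf t_v=\mathsf t_w\ne0\}}-\omega_{vw}\big).
\]
Under $\bbQ$ and given the spins, the terms are independent and centred, and each has range at most $1$. So $\bbQ[\exp(\theta W-\theta^2|\mathcal F|/8)]\le1$ for all $\theta>0$. By Jensen's inequality and~\eqref{eq:Delta},
\[
\theta\,\bbQ[W|\mathcal D]-\tfrac{\theta^2}8\,\bbQ[\,|\mathcal F|\;|\mathcal D]\le\Delta_j.
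\]

Fix the spins and all edges except $vw$. The corresponding term of $W\1_{\mathcal D}$ has mean zero unless $vw$ is pivotal for $\mathcal D$. If it is pivotal, then both endpoints are connected to sources, so $\mathsf t_v=\mathsf t_w=1$. The mean is then $q(1-q)$, which is $q$ times the probability that $vw$ is closed. Hence
\[
\bbQ[W|\mathcal D]=q\,\bbE[\#\{\text{contacts in }\mathcal F\}].
\]
Optimising over $\theta$ gives the result.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cross}}

Since $p_1$ and $p_2$ are linearly independent, we may fix $w_1,w_2\in\bbZ^d$ such that
\[
p_i\cdot w_i>2\quad\text{and}\quad p_i\cdot w_{3-i}<-1,\qquad i=1,2.
\]
For a spin configuration and a vertex $v$, define the events
\begin{align*}
\mathcal G_i(v)&=\{\la(v-2ke)=\la(v+kw_{3-i})=+,\ \ \la(v+2ke)=\la(v+kw_i)=-\},\\
\mathcal I_i(v)&=\{\la(v+2ke)\ne+,\ \ \la(v+kw_i)\ne-\},\\
\mathcal S(v)&=\{\la(v-2ke)\ne-,\ \ \la(v+2ke)\ne+\}.
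\end{align*}
The event $\mathcal G_i(v)$ is what a flat interface through $v$ with normal $p_i$ produces. The event $\mathcal I_i(v)$ is an inversion, because $p_i\cdot(w_i-2e)>0$. The event $\mathcal S(v)$ only indicates that an interface is present.

For a column $x$ meeting $U_5$, let $G_i(x)$, $I_i(x)$ and $S_i(x)$ be the expected numbers, under $\mu^{\sZ_i}$, of vertices $v\in x\cap U_5$ at which these three events occur.

\smallskip\noindent\textbf{Step 1: regular columns.}
We first show that $G_i(x)\ge k$ for all but $o(L^{d-1})$ of these columns. Take $z\in[3D,4D]$, and sum
\[
\1_{\{\la(v-ke)=+\}}-\1_{\{\la(v+ke)=+\}}
\]
over the vertices $v\in x$ with $|p\cdot v|\le z$. The sum telescopes. It is at least $2k$ minus the number of vertices with $\la\ne\vs^{\sZ_i}$ among the $4k$ vertices at its two ends.

Average over $z$, and apply Lemma~\ref{lem:straight}(a) and Markov's inequality. For all but $o(L^{d-1})$ columns, the expected number of $v\in x\cap U_5$ with
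\[
\la(v-ke)=+\quad\text{and}\quad\la(v+ke)\ne+
\]
is at least $2k-o(k)$. At such a vertex, either $\mathcal G_i(v)$ occurs, or there is an inversion at one of four fixed offsets from $v$. These inversions have directions $e$, $-e-w_{3-i}$, $e$ and $w_i-e$, all of which have positive scalar product with $p_i$. So Lemma~\ref{lem:straight}(c) proves the claim.

At least $L^{d-1}/5$ columns meet $U_5$. By Lemma~\ref{lem:straight}(b)--(c) and Markov's inequality, at least $L^{d-1}/10$ of them satisfy
\begin{equation}\label{eq:regular}
G_i(x)\ge k,\qquad I_i(x)=o(k),\qquad S_i(x)\le Ck\qquad\text{for }i=1,2,
\end{equation}
uniformly in $x$. We call these columns \emph{regular}.

Below, $(v,j)$ ranges over the pairs such that $v$ and $v+je$ belong to $U_5$ and to a regular column. For a given $j$, probabilities refer to the duplicated system with shift $j$. In that system, $\sigma^2$ seen from $v$ has the law of $\mu^{\sZ_2}$ seen from $v+je$. The two configurations are independent, so sums over the pairs $(v,j)$ of one column factorise.

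\smallskip\noindent\textbf{Step 2: crossings are connected to both kinds of sources.}
Call $v$ \emph{marked} if the average of $\mathsf s$ is at least $0.8\,m^*$ on $v-2ke+\La_r$ and at most $-0.8\,m^*$ on $v+2ke+\La_r$. Being marked depends on $\mathsf s$ only. By~\eqref{eq:super} with $\gamma=m^*/10$, if $v$ is marked then both configurations satisfy $\mathcal S(v)$, except on an event of probability smaller than any power of $1/D$. By~\eqref{eq:regular},
\begin{equation}\label{eq:marked}
\sum_{(v,j)}\bbP[v\text{ is marked}]\le Ck^2L^{d-1}.
\end{equation}

Call $v$ a \emph{crossing} if $\sigma^1\in\mathcal G_1(v)$ and $\sigma^2\in\mathcal G_2(v)$. A crossing is marked. Suppose that $v$ is a crossing and that the box $v+kw_1+\La_r$ does not meet $\mathsf C^-$. Flip the sign of $\mathsf t$ on all clusters that contain no source. The new pair $(\tilde\sigma^1,\tilde\sigma^2)$ has the same law as $(\sigma^1,\sigma^2)$, and the same $\mathsf s$.

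On the box above, $\tilde\sigma^1\ge\sigma^2$. Indeed, $\tilde\sigma^1=+1$ on $\mathsf C^+$, and $\tilde\sigma^1=\sigma^2$ everywhere else in the box. So the label of $\tilde\sigma^1$ at $v+kw_1$ is not $-$. Since $v$ is still marked, up to a negligible event we have
\[
\tilde\sigma^1\in\mathcal I_1(v)\quad\text{and}\quad\tilde\sigma^2\in\mathcal S(v).
\]
Symmetrically, if $v+kw_2+\La_r$ does not meet $\mathsf C^+$, then $\tilde\sigma^2\in\mathcal I_2(v)$ and $\tilde\sigma^1\in\mathcal S(v)$, up to a negligible event.

Let $W_v=v+\La_{C_1k}$, where the constant $C_1$ is large enough for $W_v$ to contain the four boxes that define a crossing. Let $\mathcal X(v)$ be the event that $v$ is a crossing and that $W_v$ meets both $\mathsf C^+$ and $\mathsf C^-$. For a regular column $x$, we have shown that
\begin{equation}\label{eq:both}
\sum_{(v,j):\,v\in x}\bbP[\mathcal X(v)]\ge G_1(x)G_2(x)-I_1(x)S_2(x)-I_2(x)S_1(x)-o(1)\ge k^2/2.
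\end{equation}

\smallskip\noindent\textbf{Step 3: surgery.}
On $\mathcal X(v)$, take a shortest lattice path in $W_v$ from $\mathsf C^+$ to $\mathsf C^-$. It has length at most $Ck$, and its interior vertices belong to neither set. Modify the configuration as follows:
\begin{itemize}
\item set $(\sigma^1,\sigma^2)=(+1,-1)$ on the interior vertices of the path;
\item open all edges of the path except the last one;
\item close all other edges incident to the interior vertices.
\end{itemize}
The result is an admissible configuration in which the last edge of the path is a contact. The vertex $v$ remains marked, because the averages of $\mathsf s$ were at least $0.9\,m^*$ in absolute value and $k=o(r^d)$.

The weight of the configuration changes by a factor at least $e^{-Ck}$, and each image has at most $e^{Ck}$ preimages. Therefore
\begin{equation}\label{eq:surgery}
\bbP[v\text{ is marked and }W_v\text{ contains a contact}]\ge e^{-Ck}\,\bbP[\mathcal X(v)].
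\end{equation}

\smallskip\noindent\textbf{Step 4: conclusion.}
For each $j$, let $\mathcal F_j$ be the set of edges of the boxes $W_v$, where $v$ is marked and $(v,j)$ is one of our pairs. Each edge belongs to at most $Ck^d$ such boxes. By~\eqref{eq:marked}, \eqref{eq:both} and~\eqref{eq:surgery},
\[
\sum_j\bbE|\mathcal F_j|\le Ck^{d+2}L^{d-1},\qquad\sum_j\bbE[\#\{\text{contacts in }\mathcal F_j\}]\ge e^{-Ck}L^{d-1}.
\]
Lemma~\ref{lem:contact} and the Cauchy--Schwarz inequality give
\[
\sum_j\Delta_j\ge e^{-Ck}L^{d-1}=D^{-o(1)}L^{d-1}.
\]
This proves Proposition~\ref{prop:cross}.\qed

\section{Gibbs measures: proof of Corollary~\ref{cor:gibbs}}\label{sec:gibbs}

For a set $\mathcal K$ with piecewise linear boundary, write $P_u(\mathcal K)=\int_{\partial\mathcal K\cap(-u,u)^d}\tau(\nu)$. We will show that the asymptotic shape of a Gibbs measure minimises this quantity, and that cones with an edge do not.

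Suppose that the cone $\mathcal K$ is neither a half-space nor the whole space. Near some point of $(-1,1)^d$, it is then the product of $\bbR^{d-2}$ with a planar cone. Moreover, one of the sectors of this planar cone, or of its complement, has angle less than $\pi$. Cut off the tip of that sector to depth $\delta$, along a small fixed patch of the edge. By Theorem~\ref{thm:main}, this saves $c\delta$, while the ends of the patch cost $O(\delta^2)$.

We thus obtain a set $\mathcal K'$, equal to $\mathcal K$ outside a compact subset of $(-1,1)^d$, such that
\begin{equation}\label{eq:chamfer}
P_u(\mathcal K')<P_u(\mathcal K)\qquad\text{for all }u\ge1.
\end{equation}

Let $(\omega,\sigma)$ be the Edwards--Sokal coupling for $\mu$, and let $R\to\infty$. Take $r,n,m$ of orders $R^{1/4},R^{1/2},R^{3/4}$, and $\ell$ of order $\log^3n$.

\smallskip\noindent\textbf{Step 1: few wrong blocks.}
Call a block \emph{wrong} if it is bad, or if its colour differs from $\vs^{R\mathcal K}$ at one of its vertices. Given the spins outside $\La_{3R}$, the law of $\omega$ is at most $e^{CR^{d-1}}\phi^1_{\La_{3R}}$. By~\eqref{eq:bad}, the expected number of bad blocks in $\La_{5R/2}$ is $O(R^{d-1})$.

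We have $\mu[\sigma_v]=\bbE[\sigma_vY_v]$, and $\bbE[Y_v]\le m^*+o(1)$ by~\eqref{eq:Y}. The hypothesis on $\mu$ therefore implies that the vertices with $Y_v=1$ and $\sigma_v\ne\vs_v^{R\mathcal K}$ have expected density $o(1)$ in $\La_{3R}$. It follows that the wrong blocks have expected density $o(1)$ in $\La_{5R/2}$.

Hence we may choose $R'\in[R,2R]$ with the following property. For $Q=\La_{R'}$, the expected number of vertices of $\partial Q$ within distance $2\ell$ of a wrong block is $o(R^{d-1})$. Along a subsequence, $R'/R$ converges to some $u\in[1,2]$.

\smallskip\noindent\textbf{Step 2: cost of the boundary condition.}
Condition on the spins outside $\La_{3R}$ and on the edges that do not meet $Q$. Inside $Q$, the law of $\omega$ is then a measure $\phi_Q^\xi$, conditioned on not connecting opposite spins of $\partial\La_{3R}$.

Let $\Gamma$ be a smallest subset of $\partial Q$ such that each cluster of the revealed edges satisfies two conditions:
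\begin{itemize}
\item $\vs^{R\mathcal K}$ is constant on the vertices of the cluster in $\partial Q\setminus\Gamma$;
\item if the cluster reaches $\partial\La_{3R}$, this constant is the spin of the cluster.
\end{itemize}
The set of vertices of $\partial Q$ within distance $2\ell$ of a wrong block has these properties. Indeed, any other vertex either has a revealed cluster of diameter less than $\ell$, on which $\vs^{R\mathcal K}$ is constant, or has spin $\vs^{R\mathcal K}$. So $\bbE|\Gamma|=o(R^{d-1})$.

The conditioning event occurs as soon as the edges from $\Gamma$ to $Q$ are closed and no open path of edges meeting $Q$ joins $\partial Q\cap R\mathcal K$ to $\partial Q\setminus R\mathcal K$. By~\eqref{eq:ES} and monotonicity, its probability is at least $\exp(-F_Q(R\mathcal K)-C|\Gamma|)$. Apply Proposition~\ref{prop:local} conditionally, with $\Omega=\La_{R'-200m}$. This gives
\[
\bbE\sum_\Omega\tau(a)\le F_Q(R\mathcal K)+o(R^{d-1}).
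\]

\smallskip\noindent\textbf{Step 3: comparison.}
The sets $R\mathcal K$ and $R\mathcal K'$ agree on $\partial Q$, so $F_Q(R\mathcal K)=F_Q(R\mathcal K')$. Apply~\eqref{eq:glue} to $R\mathcal K'$ with a grid of cubes of fixed size, and average over the position of the grid. Letting the size of the cubes tend to infinity after $R$, we obtain
\[
F_Q(R\mathcal K)\le(P_u(\mathcal K')+o(1))R^{d-1}.
\]

On the other hand, Step 1 shows that $S(R\,\cdot)$ converges in mean to $\1_{\mathcal K}$ in $L^1((-u,u)^d)$. Let $\chi$ be a smooth vector field, compactly supported in $(-u,u)^d$, with values in the Wulff crystal. Then $\tau(a(v))\ge\chi(v/R)\cdot a(v)$. Sum by parts and take the supremum over $\chi$ to find
\[
\liminf_{R\to\infty}R^{1-d}\,\bbE\sum_\Omega\tau(a)\ge P_u(\mathcal K).
\]
Thus $P_u(\mathcal K)\le P_u(\mathcal K')$, which contradicts~\eqref{eq:chamfer}.\qed

\end{document}
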